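\documentclass{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cnj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fct}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}

\def\e{\epsilon}
\def\cB{{\cal B}}
\def\cT{{\cal T}}
\def\zN{{\mathbb N}}
\def\zE{{\mathbb E}}
\def\one{{\bf 1}}
\def\bx{\mathbin{\Box}}
\def\diam{{\sf diam}}
\def\dist{{\sf dist}}
\def\lev{{\sf lev}}
\def\supp{{\sf supp}}

\begin{document}

\title{Graham's pebbling inequality holds up to a constant factor, but not asymptotically}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The {\it pebbling number} $\pi(G)$ of a connected graph $G$ is the least $m$ such that $m$ pebbles, however they are placed, can bring a pebble to any chosen vertex by pebbling steps.
Graham conjectured that $\pi(G\bx H)\le\pi(G)\pi(H)$.
Asplund, Hurlbert, and Kenter (2018) proposed finding the best constant by which the right side must be multiplied, and proved that $2$ suffices for two factors.

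We show that the inequality is not even asymptotically correct.
There is an absolute constant $c>0$ such that $\pi(G\bx H)\ge(1+c)\pi(G)\pi(H)$ for pairs in which both $G$ and $H$ are arbitrarily large.

We also show that the loss does not accumulate.
For any number of connected graphs, of any orders, $\pi(G_1\bx\cdots\bx G_k)$ is at most an absolute constant times $\pi(G_1)\cdots\pi(G_k)$.
The same holds for $t$-fold pebbling numbers and for arbitrary target distributions.
\end{abstract}

\section{Introduction}
\label{s:intro}

Much of graph pebbling has grown out of one question about cartesian products, recorded by Chung \cite{Chung} and known as {\bf Graham's Conjecture}.

\begin{cnj}
\label{j:graham}
All connected graphs $G$ and $H$ satisfy $\pi(G\bx H)\le\pi(G)\pi(H)$.
\end{cnj}

Every graph $G$ in this paper is finite, simple, and connected, and has $n(G)\ge 2$ vertices.
A {\it configuration} is a function $C:V(G)\to\zN$, and its {\it size} is $|C|=\sum_vC(v)$.
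A {\it pebbling step} removes two pebbles from a vertex and puts one on a neighbor.
A {\it target distribution} is a nonzero function $D:V(G)\to\zN$, and $s(D)$ is the size of its support $\supp(D)$.
We call $C$ $D$-{\it solvable} if pebbling steps lead from $C$ to a configuration that is at least $D$ everywhere.
The least $m$ for which all configurations of size $m$ are $D$-solvable is $\pi(G,D)$.
A vertex $r$ also denotes the distribution asking for one pebble on $r$.
We write $\pi_t(G)=\max_r\pi(G,tr)$ and $\pi(G)=\pi_1(G)$.
In the {\it cartesian product} $G\bx H$, two pairs in $V(G)\times V(H)$ are adjacent if they agree in one coordinate and are adjacent in the other.
Distributions $D_i$ on graphs $G_i$ define the {\it product distribution} $D(v_1,\ldots,v_k)=\prod_iD_i(v_i)$ on $G_1\bx\cdots\bx G_k$.

Graham's inequality has been verified for products of paths \cite{Chung}, of trees \cite{Moews}, of cycles \cite{Hers,SneFos}, and of graphs with large minimum degree \cite{CzyHur}, among other families.
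Its extensions to $t$-fold pebbling and to product distributions were studied by Herscovici, Hester, and Hurlbert \cite{HHH}.
Alc\'on and Hurlbert \cite{AlcHur} used general targets to calculate $\pi_t$ for all powers of paths, and pointed to such targets as a possible tool for Conjecture \ref{j:graham}.

The work closest to ours is that of Asplund, Hurlbert, and Kenter \cite{AHK}.
They asked for the best constant $\beta$ such that $\pi(G\bx H)\le\beta\pi(G)\pi(H)$ always holds, and proved that
\begin{equation}
\label{e:AHK}
\pi(G\bx H)\le(\pi(G)+n(G))\,\pi(H)\le2\pi(G)\pi(H).
\end{equation}
For the $k^{\rm th}$ cartesian power of $G$ they deduced the bound $(\pi(G)+n(G))^k$.
Iterating their argument more economically loses a factor that is linear in $k$ (Lemma \ref{l:fiber} below).

Two questions arise.
Can the factor in (\ref{e:AHK}) be replaced by $1+o(1)$ when both graphs are large?
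Must the factor grow with the number of graphs in the product?
We prove that the answer to both is no.

By (\ref{e:AHK}), a failure by a constant factor requires that both graphs have pebbling number $O(n)$.
Our examples also have $2^{\diam}$ of order $n$.
For powers of paths, this is the range in which the wide and long formulas of \cite{AlcHur} meet, and our graphs are likewise built around blown-up paths.
The main new device is a binary tree in which pebbling behaves like betting with whole coins.
The idea that integer bets are weaker than real ones is familiar from algorithmic randomness \cite{BST}.
We combine it with a weighting of pebbles, in the general spirit of the weight functions of \cite{HurlWFL}.

The next section states the results.
Section \ref{s:tech} collects the lemmas, and Sections \ref{s:lower}--\ref{s:wide} contain the proofs of the three theorems.

\section{Main Theorems}
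\label{s:main}

The first theorem refutes the asymptotic form of Conjecture \ref{j:graham}.

\begin{thm}
\label{t:lower}
There is an absolute constant $c>0$ such that, for every $n_0$, there are graphs $G$ and $H$, each with at least $n_0$ vertices, for which
\[\pi(G\bx H)\ge(1+c)\,\pi(G)\pi(H).\]
\end{thm}

In particular the exact inequality fails.
The point of the theorem is that it cannot be repaired by excluding small factors and allowing an error of lower order.
The second theorem shows that a single constant does repair it, for all numbers of factors and all targets at once.

\begin{thm}
\label{t:upper}
There is an absolute constant $K$ with the following property.
Let $G=G_1\bx\cdots\bx G_k$, let $D_i$ be a target distribution on $G_i$, and let $D$ be the product distribution.
Then, for every $t\ge1$,
\[\pi(G,tD)\le(t+K)\prod_{i=1}^k\pi(G_i,D_i).\]
\end{thm}

Taking $t=1$ and $D_i=t_ir_i$ gives the following.

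\begin{cor}
\label{c:upper}
For all graphs $G_1,\ldots,G_k$ and positive integers $t_1,\ldots,t_k$, we have
$\pi_{t_1\cdots t_k}(G_1\bx\cdots\bx G_k)\le(K+1)\prod_i\pi_{t_i}(G_i)$.
In particular, $\pi(G_1\bx\cdots\bx G_k)\le(K+1)\prod_i\pi(G_i)$.
\end{cor}

Every graph satisfies $\pi_t(G)\le t\pi(G)$.
When this inequality has enough slack, accumulated over the factors, the constant can be lowered to $1+\e$.

\begin{thm}
\label{t:wide}
For all $\e>0$ and $t\ge2$ there is an $\eta>0$ such that, if $G=G_1\bx\cdots\bx G_k$ and $\prod_i\frac{\pi_t(G_i)}{t\pi(G_i)}\le\eta$, then
\[\pi(G)\le n(G)+\e\prod_{i=1}^k\pi(G_i).\]
\end{thm}

\begin{cor}
\label{c:exact}
Let $J$ be a graph with $\pi(J)>\max\{n(J),2^{\diam(J)}\}$.
There is a number $k_0(J)$ such that $\pi(G_1\bx\cdots\bx G_k)\le\prod_i\pi(G_i)$ whenever at least $k_0(J)$ of the factors equal $J$.
The other factors are arbitrary, as is their number.
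\end{cor}

We do not determine the best constants.
Our $c$ is extremely small and our $K$ is large, so (\ref{e:AHK}) remains the better upper bound for two factors.

\section{Technical Lemmas}
\label{s:tech}

\subsection{General Lemmas}
\label{ss:general}

We regard a step as consuming two pebbles and creating a new one.
The pebbles of the starting configuration are {\it original}.
The {\it ancestry} of a pebble is the binary tree of pebbles from which it was made; its leaves are original.
For a set $Q$ of vertices, $\one_Q$ denotes the configuration with one pebble on each vertex of $Q$.

When the target $D$ is understood, let $\tau(C)$ be the largest $t\ge0$ such that $C$ is $tD$-solvable.
Then $\tau(C+C')\ge\tau(C)+\tau(C')$, and so $\tau(C)\ge\lfloor|C|/p\rfloor$ for every integer $p\ge\pi(G,D)$.

\begin{fct}
\label{f:support}
$\pi(G,D)\ge n(G)+s(D)-1$.
\end{fct}

\begin{proof}
Fix $r\in\supp(D)$.
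Put $2s(D)-2$ pebbles on $r$ and one on each vertex outside $\supp(D)$.
No step increases
\[\lceil C(r)/2\rceil+\sum_{v\in\supp(D)-r}C(v)+\sum_{v\notin\supp(D)}\lfloor C(v)/2\rfloor.\]
This quantity starts at $s(D)-1$, and would be at least $s(D)$ after a solution.
\end{proof}

In this subsection and the next, each factor $G_i$ comes with a target $D_i$ and an integer $p_i\ge\pi(G_i,D_i)$.
A product $F$ of some of the factors carries the product distribution, and $P_F$ denotes the product of their numbers $p_i$.
Thus $n(F)\le P_F$.
A $G$-{\it fiber} of $G\bx H$ is a set $V(G)\times\{y\}$.
The following lemma is the argument behind (\ref{e:AHK}).

\begin{lem}
\label{l:fiber}
{\bf (Fiber Lemma)}
Given $C$ on $G\bx H$, let $C'(y)$ be the value of $\tau$ on the restriction of $C$ to the $G$-fiber over $y$.
Then $\tau(C)\ge\tau(C')$.
Consequently, every configuration $C$ on a product $F$ of $k$ factors has $\tau(C)\ge|C|/P_F-k$.
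\end{lem}

\begin{proof}
Let $D$ be the target on $G$.
After solving inside each $G$-fiber, the copy $\{x\}\times V(H)$ of $H$ holds at least $D(x)C'$.
Now solve each of these $D(x)$ copies of $C'$ separately.
For the second statement, write $F=G_1\bx H$.
Then $|C'|\ge|C|/p_1-n(H)$, so $|C'|/P_H\ge|C|/P_F-1$, and we use induction on $k$.
\end{proof}

\begin{lem}
\label{l:prune}
{\bf (Pruning Lemma)}
Suppose that $Q$ is disjoint from $\supp(C)\cup\supp(D)$ and that $C+\one_Q$ is $D$-solvable.
Then some $D$-solvable $C'\le C+2\cdot\one_Q$ has $|C'|\le|C|$.
\end{lem}

\begin{proof}
Keep only the ancestries of the $|D|$ pebbles that meet the target.
Mark each pebble created by a step that consumes an original pebble on $Q$.
Consider the marked pebbles that lie in the ancestry of no other marked pebble.
Their ancestries are disjoint and contain every original pebble on $Q$ that is used.
The steps creating them start at distinct vertices of $Q$.
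Each of these ancestries contains a step that consumes two original pebbles.
Those two share a vertex, so both belong to $C$.
Replace each such ancestry by two pebbles on the vertex of $Q$ where its last step starts.
\end{proof}

\subsection{Spreading Lemmas}
\label{ss:spread}

For a configuration $C$ on a product $F$, define $\Phi(C)=P_F^{-1}\sum_v\sqrt{C(v)}$.
This is large only when many vertices hold many pebbles.
Such configurations gain a fixed factor in every coordinate.

\begin{lem}
\label{l:sqrt}
{\bf (Square Root Lemma)}
On a product of $k$ factors,
\[\sqrt{\tau(C)}-150\ge1.01^k\,(\Phi(C)-150).\]
\end{lem}

\begin{proof}
First let $k=1$.
Write $p=p_1$, $D=D_1$, and $\mu=|C|/p$, and assume that $\mu>0$.
We claim that
\begin{equation}
\label{e:one}
\Phi(C)^2\le\tfrac{36}{37}(\tau(C)+2).
\end{equation}
Pad the list of values of $C$ with zeros to obtain $p$ numbers $c_1,\ldots,c_p$.
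Then
\begin{equation}
\label{e:var}
\frac1p\sum_i(\sqrt{c_i}-\sqrt\mu)^2=2\mu-2\sqrt\mu\,\Phi(C).
\end{equation}
Let $V'=\{v:C(v)\ge\mu/4\}$.
If $|V'|\le3p/4$ then the left side of (\ref{e:var}) is at least $\mu/16$.
Hence $\Phi(C)\le\frac{31}{32}\sqrt\mu$, and (\ref{e:one}) follows from $\mu<\tau(C)+1$.

Suppose that $|V'|>3p/4$.
By Fact \ref{f:support}, $|V'\setminus\supp(D)|\ge2|V'|-p-1>p/2-1$.
So we can choose $Q\subseteq V'\setminus\supp(D)$ of size $q=\lfloor p/2\rfloor\ge p/3$.
Let $j=\lfloor\mu/12\rfloor$.
Each vertex of $Q$ has at least $2j$ pebbles, and $V'\setminus Q$ has at least $p\mu/16\ge j(p-q)$ pebbles in total.
From the latter, form $j$ disjoint configurations of size $p-q$.
Each becomes solvable when $\one_Q$ is added.
By the Pruning Lemma \ref{l:prune}, $C$ contains $j$ disjoint solvable configurations of size at most $p-q$.
Therefore
\[\tau(C)\ge j+\Big\lfloor\frac{|C|-j(p-q)}p\Big\rfloor>\mu+\frac j3-1>\frac{37}{36}\mu-2.\]
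Since $\Phi(C)^2\le\mu$ by (\ref{e:var}), this proves (\ref{e:one}).

It follows that $\sqrt{\tau(C)}\ge1.01\,\Phi(C)-1.5$, which is the case $k=1$.
For $k>1$, sum this inequality over the $G_1$-fibers, of which there are at most $p_2\cdots p_k$.
The configuration $C'$ of the Fiber Lemma \ref{l:fiber} then satisfies $\Phi(C')-150\ge1.01(\Phi(C)-150)$, and induction finishes the proof.
\end{proof}

The Fiber Lemma discards a remainder in each fiber.
We now show that the remainders can be used, provided that we have a few identical copies of them.
We need the standard fact that a graph on $n$ vertices with minimum degree at least $\ell$ has a dominating set of size at most $n(1+\ln(\ell+1))/(\ell+1)$; see \cite[Theorem 1.2.2]{AloSpe}.
For $\ell=\lfloor m/4\rfloor$, put
\[\beta_m=\frac{1+\ln(\ell+1)}{\ell+1}\qquad\hbox{and}\qquad\alpha_a(m)=302\,\beta_m^{a/2}.\]
Note that $\alpha_1(m)\to0$ and that $\sum_m\alpha_3(m)$ converges.

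\begin{lem}
\label{l:rem}
{\bf (Remainder Lemma)}
There is an absolute constant $m_0$ such that the following holds for $m\ge m_0$ and $a\in\{1,3\}$.
Let $F=G_0\bx G_1\bx\cdots\bx G_m$, and let $E$ be a configuration with at most $p_0$ pebbles in each $G_0$-fiber.
If $|E|\ge\alpha_a(m)P_F$ then $\tau(2^aE)\ge8$.
\end{lem}

\begin{proof}
Write $F=G_0\bx X\bx Y$, where $Y$ consists of $a$ groups of $\ell$ factors and $X$ consists of the other $m-a\ell\ge m/4$ factors.
The product of each group has minimum degree at least $\ell$.
Multiplying dominating sets of these products gives $Z\subseteq V(Y)$, with $|Z|\le\beta_m^aP_Y$, such that every vertex of $Y$ is within distance $a$ of $Z$.
Partition $V(Y)$ into nonempty cells $Y_z$, for $z\in Z$, with $Y_z$ within distance $a$ of $z$.

Starting from $2^aE$, we can move one copy of each pebble of $E$, changing only its $Y$-coordinate, to the center $z$ of its cell.
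Let $p_0w(x,z)$ be the number of these pebbles in the $G_0$-fiber over $(x,z)$.
Then $w(x,z)\le|Y_z|$.
The numbers $u_z=P_X^{-1}\sum_xw(x,z)$ satisfy $\sum_zu_z\ge\alpha_a(m)P_Y$.

Solving in the $G_0$-fibers gives, for each $z$, the configuration $C_z(x)=\lfloor w(x,z)\rfloor$ on $X$.
Since $\sqrt{\lfloor w\rfloor}\ge\sqrt w-1\ge w/\sqrt{|Y_z|}-1$, we have $\Phi(C_z)\ge u_z/\sqrt{|Y_z|}-1$.
Now use the Square Root Lemma \ref{l:sqrt}, the inequality $\max\{u-v,0\}^2\ge u^2/2-v^2$ for $u,v\ge0$, and the Cauchy--Schwarz inequality:
\begin{align*}
\sum_z\tau(C_z)
&\ge1.01^{m/2}\Big(\sum_z\frac{u_z^2}{2|Y_z|}-151^2|Z|\Big)\\
&\ge1.01^{m/2}\Big(\frac{\alpha_a(m)^2}2-151^2\beta_m^a\Big)P_Y
=1.01^{m/2}\,151^2\beta_m^aP_Y.
\end{align*}
For large $m$ this is at least $(m+8)P_Y$.
Since $Y$ has at most $m$ factors, the Fiber Lemma \ref{l:fiber} gives $\tau(2^aE)\ge8$.
\end{proof}

\subsection{Martingale Lemma}
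\label{ss:mart}

Identify the vertices of the complete binary tree of depth $R$ with the binary strings of length at most $R$.
The empty string $\emptyset$ is its {\it top}.
Fix a linear order of the leaves in which the number of ones is nondecreasing.
An {\it integer martingale} is a function $N$ from the tree to $\zN$ such that $N(v)=(N(v0)+N(v1))/2$ whenever $v$ is not a leaf.
Below, $\xi$ is a uniformly random leaf.

A real-valued martingale can concentrate on any half of the leaves while only doubling its starting value.
A bounded integer martingale cannot noticeably favor any interval of our order.

\begin{lem}
\label{l:mart}
{\bf (Martingale Lemma)}
Let $A$ be a positive integer and let $\delta>0$.
If $R$ is large enough, then every integer martingale $N$ and every interval $I$ of leaves satisfy
\[\zE\big[\min\{N(\xi),A\}\,\one_I(\xi)\big]\le(\Pr[\xi\in I]+\delta)\,N(\emptyset).\]
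\end{lem}

\begin{proof}
We may assume that $N(\emptyset)\ge1$, so an additive error $\delta$ suffices.
A sum of $j$ fair bits takes each value with probability $O((j+1)^{-1/2})$.
Thus, after increasing its probability by $O(R^{-1/2})$, we may assume that $I$ consists of all leaves having between $a$ and $b$ ones.

Let $\xi_i$ be the prefix of $\xi$ of length $i$, and put $u_i=\min\{N(\xi_i),A\}$ and $f_i=\Pr[\xi\in I\mid\xi_i]$.
Then $(f_i)$ is a nonnegative martingale and $(u_i)$ is a supermartingale.
As $A-u_i\ge0$, we have $\zE(A-u_{i+1})^2\ge\zE(A-u_i)^2+\zE(u_{i+1}-u_i)^2$.
Because the $u_i$ are integers,
\[\sum_i\zE|u_{i+1}-u_i|\le\sum_i\zE(u_{i+1}-u_i)^2\le A^2.\]

Let $h=R-\lceil R^{1/3}\rceil$.
For $i<h$, the difference $f_{i+1}-f_i$ is bounded by a point probability of a sum of $R-i-1$ bits, and so is $O(R^{-1/6})$.
Also $\zE[u_{i+1}f_{i+1}-u_if_i]\le\zE[(u_{i+1}-u_i)(f_{i+1}-f_i)]$.
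Summing over $i<h$ yields
\[\zE[u_Rf_h]\le\zE[u_hf_h]\le N(\emptyset)f_0+O(A^2R^{-1/6}).\]
Finally, $f_h=\one_I(\xi)$ unless the number of ones in $\xi_h$ is within $R-h$ of $a$ or $b$.
This event has probability $O(R^{-1/6})$.
So replacing $f_h$ by $\one_I(\xi)$ on the left costs $O(AR^{-1/6})$.
\end{proof}

\subsection{Frame Lemma}
\label{ss:frame}

Both graphs of Theorem \ref{t:lower} are of the following kind.
Fix an integer $L\ge80$ and a power of two $m$.
Let $d$ be large and even, put $\rho=2^d$, and define $b$ by $mb=4^{-L}\rho$.
A {\it frame} consists of the following parts.
All paths have new interior vertices.

\begin{itemize}
\item
An independent set $Z$ of {\it sources}, a vertex $o_1$ adjacent to every source, and a vertex $o_2$ adjacent to $o_1$.
\item
Disjoint independent sets $B_{i,j}$ of size $b$, called {\it blocks}, for $1\le i\le m$ and $3\le j\le L+2$.
All edges are present between $o_2$ and $B_{i,3}$, and between $B_{i,j}$ and $B_{i,j+1}$.
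The blocks with first index $i$ form {\it chain} $i$.
\item
A {\it hub} $x$.
Each block $B_{i,j}$ has a {\it gate}, which is a vertex adjacent to the whole block and joined to $x$ by a path of length $d/2-j$.
\item
A root $r$ and a nonempty family of {\it routes}, to be specified.
Each route is a subgraph on $O(d)$ new vertices, one of which is adjacent to $r$.
It may also have edges to the sources, to $o_2$, and to the blocks.
\item
A path of length $d/2-1$, called a {\it spoke}, from $x$ to each of $o_1$, $o_2$, and the vertices of the routes.
\end{itemize}

The numbers of sources and of routes will not depend on $d$.
Hence only $O(d^2)$ vertices lie outside the blocks.
The number of vertices in the blocks is
\begin{equation}
\label{e:bulk}
Lmb\le2^{-L-4}\rho.
\end{equation}
The sources and $r$ are within distance $d/2$ of $x$, and all other vertices are within distance $d/2-1$.

\begin{lem}
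\label{l:frame}
{\bf (Frame Lemma)}
Fix a power of two $\e<1$.
Suppose that a frame has the following two properties.
\begin{enumerate}
\item[\rm(F1)]
If $S$ is a set of block vertices that meets at most one block of each chain, then $\one_S$ together with any $(1+\e)\rho-4|S|$ pebbles on $Z$ is $r$-solvable.
\item[\rm(F2)]
Any $2^{L+1}$ pebbles on distinct vertices of one block, together with $\rho/2$ pebbles on $r$, can reach each source.
\end{enumerate}
If $d$ is large, then its pebbling number is at most $(1+2\e)\rho$.
\end{lem}

\begin{proof}
Let $|C|=(1+2\e)\rho$.
Let $S$ be the set of block vertices with an odd number of pebbles, let $X$ be the number of pebbles on $Z\cup\{r\}$, and let $Y=|C|-|S|-X$.
Move the pairs on each block to its gate, and then move everything outside the blocks toward $x$.
This brings at least
\begin{equation}
\label{e:hub}
2^{-d/2}(X+2Y)-O(d^2)
\end{equation}
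pebbles to $x$.
Since $X+Y\ge3\rho/4$, every target outside $Z\cup\{r\}$ is reached.
If $X+2Y\ge(1+\e)\rho$ then every target is reached.
So we may assume that $|S|>Y+\e\rho$, and hence that $X\ge|C|-2|S|\ge3\rho/4$.

Suppose that the target is a source.
We are done if some source has four pebbles.
Otherwise $C(r)\ge\rho/2$.
As $|S|>\e\rho$, some block contains $2^{L+1}$ vertices of $S$, and (F2) applies.

Suppose that the target is $r$, so that we may assume $C(r)=0$.
Repeatedly remove from $S$ two vertices in different blocks of the same chain, until this is impossible.
If at least half of $S$ remains, then (F1) applies to what remains.
Otherwise we have removed at least $|S|/4$ pairs.

Consider such a pair $u\in B_{i,j}$, $u^*\in B_{i,j^*}$, with $j<j^*$.
By going up the chain through $u$ and using the pebble there, $2^{j^*}-2^j$ source pebbles bring a second pebble to $u^*$.
One more step puts a pebble on the gate of $B_{i,j^*}$.
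In the count (\ref{e:hub}), that pebble is worth $2^{j^*}$ source pebbles, a gain of $2^j\ge8$.
By (\ref{e:bulk}), there are enough source pebbles to treat all pairs, and gathering them through $o_1$ wastes at most $|Z|$.
Thus $x$ receives at least $2^{-d/2}(X+2|S|)-O(d^2)\ge2^{d/2}$ pebbles, which suffices.
\end{proof}

\section{Proof of Theorem \ref{t:lower}}
\label{s:lower}

In each factor, single pebbles on the blocks save more source pebbles than their own number.
Either many of them lie on different levels of a chain and help one another, or some route is tailored to them.
In the product we will place single pebbles so that neither happens.
No two will help one another, and the last step of a solution will commit it to one route of one factor, which profits too little from them.

We first fix the constants.
Put
\[q=2^{80},\qquad L=80q,\qquad w=80\cdot4^{-L-80},\]
and let $\e$ be a power of two with $\e\le w/100$.
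The parameters of $H$ carry primes.
We choose the remaining numbers in this order:
\begin{enumerate}
\item a large even $d'$, with $\rho'=2^{d'}$;
\item $A=4\rho'/\e^2$;
\item a depth $R$, with $2^R\ge8/\e$, for which Lemma \ref{l:mart} holds with this $A$ and with $\delta=\e/(2L+4)$;
\item a large even $d$, with $\rho=2^d$.
\end{enumerate}

The {\it level} $\lev(v)$ of a vertex of a frame is its distance from the set of sources.
In both of our frames, $B_{i,j}$ has level $j$, its neighbors outside the blocks other than $o_2$ have level $j+1$, and the hub has level $d/2$.
A shortest path from $B_{i,j}$ to the hub ends with a whole spoke or a whole gate path, so its length is at least $d/2+1-j$.
Hence
\begin{equation}
\label{e:detour}
\hbox{a walk from a source through a block to the hub has length at least }d/2+1.
\end{equation}

\subsection{The Graph $H$}

The frame $H$ has one source $z'$, root $r'$, and $m'=2^{83}$ chains of $L'=80$ blocks.
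Call a set $\cB$ of blocks {\it admissible} if $\sum_{B\in\cB}2^{\lev(B)}\le5m'$.
For each admissible $\cB$ there is one route.
It is a path $v_3,\ldots,v_{d'-1}$, with $v_3$ adjacent to $o_2$, with $v_{d'-1}$ adjacent to $r'$, and with $v_{j+1}$ adjacent to every vertex of every block of level $j$ in $\cB$.
Then $\lev(v_j)=j$ and $\lev(r')=d'$.

\begin{lem}
\label{l:H}
We have $\pi(H)\le(1+2\e)\rho'$.
Moreover, for each neighbor $y'$ of $r'$, the block vertices $u'$ on shortest paths from $z'$ to $y'$ satisfy $\sum2^{\lev(u')}\le10m'b'$.
\end{lem}

\begin{proof}
Let $S$ be as in (F1), and suppose that it meets $m_j$ blocks of level $j$.
Among these, choose $\lceil4m_j/2^j\rceil$ blocks containing the most vertices of $S$.
The set of chosen blocks is admissible, since $\sum_j(4m_j+2^j)\le4m'+2^{83}=5m'$.
On its route, a pebble in a chosen block of level $j$ lets us reach $v_{j+1}$ with $2^j$ source pebbles instead of $2^{j+1}$.
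By (\ref{e:bulk}), we can afford to use all such pebbles.
The total saving is at least $4|S|$, which proves (F1).

For (F2), let the block $B$ have level $j$, and use the route of $\{B\}$.
From $r'$ we move $2^j$ pebbles to $v_{j+1}$.
Passing through $2^{j-1}$ occupied vertices of $B$, they put $2^{j-1}$ pebbles on one vertex of level $j-1$, and these reach $z'$.
The Frame Lemma \ref{l:frame} now gives the first statement.

By (\ref{e:detour}), a shortest path from $z'$ to $y'$ that meets a block avoids the hub.
Its level increases at every step.
So it climbs one chain and leaves from a block of the set $\cB$ that defines the route of $y'$.
The sum in question is therefore at most $\sum_{B\in\cB}2b'2^{\lev(B)}\le10m'b'$.
\end{proof}

\subsection{The Graph $G$}

The frame $G$ has $2^{R-1}$ sources and $m=\e2^R$ chains of $L$ blocks.
Put $U=\rho/2^R$.
A route consists of a complete binary tree of depth $R$, whose top is adjacent to $r$, together with a path ending at each leaf $\xi$, called its {\it stem}.
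There are three kinds of stems, and the kind determines a number $\theta(\xi)$.

\begin{center}
\begin{tabular}{l|l|l|l}
stem & starts at & length & $\theta(\xi)$\\
\hline
{\it short} & a source & $d-R-2$ & $1/2$\\
{\it long} & $o_2$ & $d-R-2$ & $2$\\
{\it from $B_{i,j}$} & a new vertex adjacent to all of $B_{i,j}$ & $d-R-j-1$ & $1+4/2^j$
\end{tabular}
\end{center}

The graph $G$ has one route for each way of assigning stems to the leaves, including the choices of sources and blocks, such that
\begin{itemize}
\item at most one block of each chain is used,
\item $\theta$ is nondecreasing in the order of Section \ref{ss:mart}, and
\item the average $\bar\theta$ of $\theta$ over the leaves is at least $1$.
\end{itemize}

\begin{lem}
\label{l:G}
$\pi(G)\le(1+2\e)\rho$.
\end{lem}

\begin{proof}
Every source starts a short stem of some route, and so is within distance $d-1$ of $r$.
This gives (F2).

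For (F1), it is enough to put two pebbles on each leaf of one route.
A short stem needs $U/2$ pebbles on its own source.
A long stem needs $2U$ source pebbles.
A stem from $B_{i,j}$ needs $U$ source pebbles, if it also uses $U/2^j$ pebbles on distinct vertices of $B_{i,j}$.
In the last two cases the source pebbles pass through $o_1$ and may come from any sources.
Thus a route that uses $\sigma$ pebbles of $\one_S$ needs $\rho\bar\theta-4\sigma$ source pebbles.

Give each block $B_{i,j}$ exactly $\lfloor|S\cap B_{i,j}|\,2^j/U\rfloor$ stems.
Then $\sigma\ge|S|-mU/8=|S|-\e\rho/8$, and by (\ref{e:bulk}) at most a quarter of the leaves are taken.
If all other stems were long we would have $\bar\theta\ge1$, and if all were short we would have $\bar\theta\le3/4$.
So we can choose the number of short stems to make $1\le\bar\theta\le1+2^{1-R}$.
We assign the stems to the leaves in order of $\theta$.

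The sources hold at least $3\rho/4$ pebbles, and $|Z|\,U/2=\rho/4$.
So we can form $2^R$ disjoint piles of $U/2$ pebbles, each on a single source, and attach each short stem to its own pile.
Allowing one wasted pebble per source, this route needs at most
\[\rho+2U+\e\rho/2-4|S|+|Z|\le(1+\e)\rho-4|S|\]
source pebbles.
Hence the Frame Lemma \ref{l:frame} applies.
\end{proof}

For a vertex $v$ at depth $i$ in the tree of a route, put $\nu(v)=d-1-i$, and put $\nu(r)=d$.
The {\it excess} of a walk from a source to such a vertex $v$ is its length minus $\nu(v)$.

\begin{lem}
\label{l:excess}
Consider a walk from a source whose last step enters the tree of a route from outside that tree, at the vertex $v$.
\begin{enumerate}
\item
If $v$ is the top, the excess is at least $0$, and is at least $1$ if the walk meets a block.
\item
If $v$ is not the top, the excess is at least $1$, unless the walk is exactly the short stem of $v$.
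\item
If $v$ is not the top and the walk meets a block, the excess is at least $2$, unless $v$ has a stem from a block and the walk goes straight up the chain to that block and along the stem.
In that case the excess is $1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cT$ consist of $r$ and all the trees.
Suppose first that the last step is the first arrival in $\cT$.
If the walk visits the hub, its length is at least $d-1$.
If it also meets a block, its length is at least $d$; this follows from (\ref{e:detour}) when the block comes first, and otherwise from the blocks being farther than $d/2$ from $\cT$.
If the walk avoids the hub, it traverses the stem of $v$.
The direct walks along short, long, and block stems have excess $-1$, $1$, and $1$, respectively.
Any other walk through a short stem is longer by at least $2$.
Meeting a block adds at least $6$ for a short stem and at least $2$ for a long one.
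So all three statements hold at the first arrival.

Afterward, a step inside $\cT$ preserves the excess if it goes toward $r$, and adds $2$ otherwise.
An excursion out of $\cT$ adds at least $2$ if it returns to the same vertex.
If it returns elsewhere or meets a block, it has length at least $d/2$, and so adds at least $d/2-R-1\ge4$.
A last step that is not the first arrival either ends an excursion or goes from $r$ to a top.
The excess is then at least $1$, and at least $3$ if the walk meets a block.
\end{proof}

\subsection{The Configuration}

Split the block levels $3,\ldots,L+2$ of $G$ into $80$ intervals of $q$ consecutive integers.
Name them $I_3,\ldots,I_{82}$ in {\it decreasing} order.
On each block of $H$ of level $j'$, let $f$ be a function that takes each value in $I_{j'}$ exactly $b'/q$ times.
Call a pair $(u,u')$ of block vertices a {\it single} if $\lev(u)=f(u')$.
Each block vertex of $H$ is in $mb$ singles, and each block vertex of $G$ is in $m'b'/q$ singles.
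The number of singles is
\[W=80\,m'b'\,mb=w\rho\rho'.\]

Let $C$ have one pebble on each single, and
\[X=(1-3\e)\rho\rho'-W/2\]
pebbles divided equally among the vertices $(z,z')$ with $z\in Z$.
All the divisions are exact when $d$ and $d'$ are large.
We will show that $C$ is not $(r,r')$-solvable.
By Lemmas \ref{l:H} and \ref{l:G}, this gives
\[\frac{\pi(G\bx H)}{\pi(G)\pi(H)}\ge\frac{1-3\e+w/2}{(1+2\e)^2}\ge1+\frac w4,\]
which proves the theorem with $c=w/4$.

Write $\Lambda(u,u')=\lev(u)+\lev(u')$.
No walk of positive length from a single to a single increases $\Lambda$ at every step.
Indeed, if such a walk raised the level in $H$, the order of the intervals would force it to lower the level in $G$.
If it made no step in $H$, its ends would have the same level in $G$.

Give each original pebble on a vertex $s$ a {\it weight} $\omega(s)$, where $\omega\ge1$ on $Z\times\{z'\}$ and $\omega\ge0$ on the singles.
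The weight of any pebble is the total weight of the original pebbles in its ancestry.

\begin{lem}
\label{l:weight}
{\bf (Weight Lemma)}
For every pebble created by a step, there are a vertex $s$ and a walk of some length $\ell$ from $s$, ending with that step, such that either
\begin{enumerate}
\item[\rm(a)] $s\in Z\times\{z'\}$ and the pebble weighs at least $\omega(s)2^\ell$, or
\item[\rm(b)] $s$ is a single and the pebble weighs at least $(2^{\Lambda(s)}+\omega(s))2^{\ell-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
We use induction on the ancestry, regarding the original pebbles on $Z\times\{z'\}$ as satisfying (a) with $\ell=0$.
If neither consumed pebble is the original pebble of a single, extend the walk of the lighter one.
Otherwise the step starts at a single $s$, and the other consumed pebble is not original.
That pebble weighs at least $2^{\Lambda(s)}$.
In case (a) this holds because its walk has length at least $\Lambda(s)$.
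In case (b) its walk starts at a single $s_0$, and so has length at least $\Lambda(s)-\Lambda(s_0)+1$.
Thus the new pebble satisfies (b) with $\ell=1$.
\end{proof}

\subsection{Entries and Their Prices}

Suppose, for a contradiction, that $C$ has an $(r,r')$-solution, and fix one.
There are two cases for the vertex where its last step starts.
\begin{itemize}
\item[] {\bf Case 1.} It is $(r,y')$, for a neighbor $y'$ of $r'$. Put $h_0=y'$.
\item[] {\bf Case 2.} It is $(y_0,r')$, for the top $y_0$ of a route of $G$. Put $h_0=r'$.
\end{itemize}
Define the {\it load} of a pebble on $(g,h)$ to be
\[\varphi(h)=2^{\dist(z',h_0)-\dist(h,h_0)}.\]
This is an integer, because the paths through the hub of $H$ show that no vertex is farther from $h_0$ than $z'$ is.
A step in the $H$ direction does not increase the total load.
Also, a walk of length $\ell$ from $z'$ to $h$ has $2^\ell\ge\varphi(h)$.
It has $2^\ell\ge2\varphi(h)$ unless it extends to a shortest path from $z'$ to $h_0$.

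For each top $y$, we select a set of pebbles on $\{y\}\times V(H)$ and call its total load $2t_y$.
In Case 2 we select only the two pebbles consumed by the last step, so $t_{y_0}=\rho'$.
In Case 1 those two pebbles have total load $\rho'$.
We follow their ancestries back within $\{r\}\times V(H)$ until we meet steps that start over the tops, and select the pebbles that these steps consume.
In both cases the selected pebbles have disjoint ancestries, and
\begin{equation}
\label{e:demand}
\sum_yt_y\ge\rho'.
\end{equation}

Let $T$ be the tree with top $y$.
Follow the ancestries of the pebbles selected over $y$ back until we meet pebbles created by steps into $V(T)\times V(H)$ from outside.
Call these pebbles {\it entries}.
The entries of all the trees have pairwise disjoint ancestries.
Let $e(v)$ be the total load of the entries on $\{v\}\times V(H)$.
The {\it price} of an entry on $(v,h)$ is its weight divided by $2^{\nu(v)}\varphi(h)$.

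\begin{lem}
\label{l:price}
An entry over a top has price at least $1$.
An entry over any other tree vertex $v$ has price at least $2$, unless one of the following holds.
\begin{enumerate}
\item
The vertex $v$ has a short stem from $z$, and the price is at least $\omega(z,z')/2$.
\item
The vertex $v$ has a stem from $B_{i,j^*}$, and the price is at least $1+\omega(s)2^{-\Lambda(s)}$ for some single $s=(u,u')$.
Here $u\in B_{i,j}$ with $j\le j^*$, and $u'$ lies on a shortest path from $z'$ to $h_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Take the walk given by the Weight Lemma \ref{l:weight}.
In case (b), precede it by a shortest path from $Z\times\{z'\}$ to $s$.
Its steps in $G$ form a walk as in Lemma \ref{l:excess}, of excess $\kappa$, say.
Its steps in $H$ form a walk of some length $\ell$ from $z'$ to $h$.
In cases (a) and (b), respectively, the price is at least
\[\omega(s)\,2^\kappa\,\frac{2^\ell}{\varphi(h)}\qquad\hbox{and}\qquad\big(1+\omega(s)2^{-\Lambda(s)}\big)\,2^{\kappa-1}\,\frac{2^\ell}{\varphi(h)}.\]
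Now apply Lemma \ref{l:excess} and the bounds on $2^\ell$ above.
\end{proof}

\subsection{The Choice of Weights}

First take $\omega=1$ on $Z\times\{z'\}$ and $\omega=0$ on the singles.
Then all prices are at least $1/2$, and the entries weigh at most $\rho\rho'$ in total.
So $\sum_\xi e(\xi)\le4\rho'2^R$, where the sum is over the leaves of all routes.
Call a leaf $\xi$ {\it overloaded} if $e(\xi)>A$.
The number of overloaded leaves is at most $4\rho'2^R/A=\e^22^R$.

We now define the weights that we will use.
Put $\omega(z,z')=4$ if $z$ starts the stem of an overloaded leaf, and $\omega(z,z')=1$ otherwise.
Let $s=(u,u')$ be a single, with $u\in B_{i,j}$ and $\lev(u')=j'$.
If some overloaded leaf has a stem from a block of chain $i$, put $\omega(s)=2^{j+j'}$.
Otherwise call $s$ {\it ordinary}, and define $\omega(s)$ as follows.
\begin{itemize}
\item[] {\bf Case 1.}
Put $\omega(s)=4\cdot2^{j'}$ if $u'$ is on a shortest path from $z'$ to $y'$, and $\omega(s)=0$ otherwise.
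\item[] {\bf Case 2.}
Put $\omega(s)=4\cdot2^{j+j'-j^*}$ if the route of $y_0$ uses a block $B_{i,j^*}$ with $j^*\ge j$, and $\omega(s)=0$ otherwise.
There is at most one such block.
\end{itemize}
Recall that in Case 2 only the route of $y_0$ has entries.
By Lemma \ref{l:price}, in both cases
\begin{equation}
\label{e:leaf}
\hbox{entries over a leaf $\xi$ have price at least $\theta(\xi)$, and at least $2$ if $\xi$ is overloaded.}
\end{equation}

Next we bound the total weight of $C$.
An overloaded leaf with a short stem accounts for extra weight $3X/|Z|\le6\rho\rho'/2^R$.
One with a stem from a block accounts for $W/m$ singles, each of weight at most $2^{L+84}$.
Since $2^{L+84}w\le1$, both amounts are at most $\rho\rho'/(\e2^R)$.
So the overloaded leaves account for at most $\e\rho\rho'$ in all.

In Case 1, Lemma \ref{l:H} shows that the ordinary singles weigh at most $4mb\cdot10m'b'=W/2$.
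In Case 2, the numbers $2^{j-j^*}$ sum to at most $2mb$ over the relevant vertices $u$.
So the ordinary singles weigh at most
\[2mb\cdot\frac{m'b'}q\cdot4\cdot2^{82}=32\,mb\,m'b'<W/2.\]
Thus, in both cases, the total weight of $C$ is at most
\begin{equation}
\label{e:total}
X+\e\rho\rho'+W/2=(1-2\e)\rho\rho'.
\end{equation}

\subsection{The Cost of a Tree}

By (\ref{e:demand}), the next lemma shows that the entries weigh at least $(1-\e)\rho\rho'$.
This contradicts (\ref{e:total}), and so completes the proof of Theorem \ref{t:lower}.

\begin{lem}
\label{l:tree}
The entries of the tree $T$ with top $y$ weigh at least $(1-\e)\rho\,t_y$.
\end{lem}

\begin{proof}
Consider the steps that lead from these entries to the pebbles selected over $y$.
For adjacent $u,v\in V(T)$, let $F(u,v)$ be the total load created over $v$ by those steps that start over $u$.
Steps in the $H$ direction do not increase load, so
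\[e(v)+\sum_uF(u,v)\ge2\sum_uF(v,u),\]
with an additional $2t_y$ on the right when $v=y$.
These inequalities remain true if we subtract $\min\{F(u,v),F(v,u)\}$ from both $F(u,v)$ and $F(v,u)$.
So we may assume that one of the two is zero on each edge.
Put $M(y)=2t_y$, and put $M(v)=2F(v,u)$ when $u$ is the parent of $v$.
If $M(v)>0$ then nothing comes to $v$ from its parent.
Hence the nonnegative integers $M(v)$ satisfy
\[M(v)\le e(v)+\tfrac12\big(M(v0)+M(v1)\big),\]
where the last term is absent at a leaf.

Working downward, at each vertex $v\ne y$ that is not a leaf, replace every unit of $e(v)$ by two units of $e(v0)$, and increase $M(v0)$ by the same two units.
This preserves the inequalities and the sum $\sum_ve(v)2^{\nu(v)}$.
Let $\hat e(\xi)\ge e(\xi)$ be the final value at the leaf $\xi$.
The units that were moved had price at least $2$.
By Lemma \ref{l:price} and (\ref{e:leaf}), the entries of $T$ therefore weigh at least
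\begin{equation}
\label{e:cost}
\frac\rho2\Big(e(y)+\zE\big[\,2\hat e(\xi)-(2-\theta(\xi))\min\{\hat e(\xi),A\}\,\big]\Big).
\end{equation}

Put $N(y)=\max\{2t_y-e(y),0\}$.
Working downward again, we can choose nonnegative integers $N(v0)\le M(v0)$ and $N(v1)\le M(v1)$ with sum $2N(v)$.
This gives an integer martingale with $N\le\hat e$ on the leaves.
The expression inside the expectation in (\ref{e:cost}) is increasing in $\hat e(\xi)$, so we may replace $\hat e$ by $N$ there.

The function $2-\theta$ takes at most $L+2$ values, all in $[0,2]$, and each on an interval of leaves.
By the Martingale Lemma \ref{l:mart},
\[\zE\big[(2-\theta(\xi))\min\{N(\xi),A\}\big]\le(2-\bar\theta+\e)N(y)\le(1+\e)N(y).\]
Since $\zE N(\xi)=N(y)$, the quantity (\ref{e:cost}) is at least $\frac\rho2\big(e(y)+(1-\e)N(y)\big)\ge(1-\e)\rho\,t_y$.
\end{proof}

\section{Proof of Theorem \ref{t:upper}}
\label{s:upper}

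We return to the notation of Sections \ref{ss:general} and \ref{ss:spread}.

\begin{proof}
Put $p_i=\pi(G_i,D_i)$.
Define $K_k=k$ for $k\le m_0$, and $K_{m+1}=K_m+8\alpha_3(m)$ for $m\ge m_0$.
This sequence is bounded.
We show by induction on $k$ that every configuration $C$ on $G$ satisfies
\begin{equation}
\label{e:eight}
\tau(8C)\ge8|C|/P_G-K_k.
\end{equation}
For $k\le m_0$ this is the Fiber Lemma \ref{l:fiber}.

Let $k=m+1>m_0$, and write $G=G_1\bx H$.
Split $C$ as $C^*+E$, where in each $G_1$-fiber the size of $C^*$ is a multiple of $p_1$ and the size of $E$ is less than $p_1$.
Let $p_1C'(y)$ be the size of $C^*$ in the fiber over $y$.
By the Fiber Lemma and induction,
\[\tau(8C^*)\ge\tau(8C')\ge8|C'|/P_H-K_m=8|C^*|/P_G-K_m.\]
We also have
\[\tau(8E)\ge8|E|/P_G-8\alpha_3(m).\]
Indeed, if $|E|<\alpha_3(m)P_G$ then the right side is negative.
Otherwise the Remainder Lemma \ref{l:rem} gives $\tau(8E)\ge8$, while $|E|\le P_G$.
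Adding the two inequalities proves (\ref{e:eight}).

An arbitrary configuration $C$ contains $8\lfloor C/8\rfloor$, whose size is at least $|C|-7P_G$.
Hence $\tau(C)\ge|C|/P_G-7-K_k$.
The theorem follows with $K=7+\lceil\sup_kK_k\rceil$.
\end{proof}

\section{Proof of Theorem \ref{t:wide}}
\label{s:wide}

\begin{proof}
Fix a target vertex of $G$, and use its coordinates as the targets in the factors.
Put $p_i=\pi(G_i)$ and $P_i=p_{i+1}\cdots p_k$.
The numbers $\gamma_i=\pi_t(G_i)/(tp_i)$ lie in $[1/t,1]$.
So $k\ge\log_t(1/\eta)$, which is large when $\eta$ is small.
Order the factors so that $\gamma_1\le\cdots\le\gamma_k$, and let $h=\lceil k/2\rceil$.
Then $\gamma_1\cdots\gamma_h\le\sqrt\eta$.

Let $C$ be unsolvable, and let $Q$ be the set of vertices with at least two pebbles.
Since $2\cdot\one_Q$ is unsolvable, the Remainder Lemma \ref{l:rem} gives $|Q|<\alpha_1(k-1)P_0$.
With $C_0=\lfloor C/8\rfloor$, we get
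\begin{equation}
\label{e:split}
|C|\le n(G)+6\alpha_1(k-1)P_0+8|C_0|.
\end{equation}

For $1\le i\le h$, define $C_i$ on $G_{i+1}\bx\cdots\bx G_k$ as follows.
If $C_{i-1}$ has $a$ pebbles in the $G_i$-fiber over $y$, put $C_i(y)=t\lfloor a/\pi_t(G_i)\rfloor$.
By the Fiber Lemma \ref{l:fiber}, each $8C_i$ is unsolvable.
Fewer than $tp_i$ pebbles of $C_{i-1}$ are left over in each fiber.
They split into $t$ configurations $E$ with at most $p_i$ pebbles per fiber, and each $8E$ is unsolvable.
By the Remainder Lemma,
\[\frac{|C_{i-1}|}{P_{i-1}}\le\gamma_i\frac{|C_i|}{P_i}+t\,\alpha_3(k-i).\]
Theorem \ref{t:upper} gives $8|C_h|\le(K+1)P_h$.
Therefore
\[\frac{8|C_0|}{P_0}\le(K+1)\sqrt\eta+8t\sum_{m\ge\lfloor k/2\rfloor}\alpha_3(m).\]
As $\eta\to0$, this bound tends to zero, and so do $\alpha_1(k-1)$ and $1/P_0$.
By (\ref{e:split}), $|C|+1\le n(G)+\e P_0$ when $\eta$ is small enough.
\end{proof}

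\begin{proof}[Proof of Corollary \ref{c:exact}]
Any $2^{\diam(J)}$ pebbles on one vertex of $J$ reach the target, so $\pi_t(J)\le2^{\diam(J)}(t+n(J))$.
Hence we can fix $t\ge2$ with $\pi_t(J)<t\pi(J)$.
If enough factors equal $J$, then the hypothesis of Theorem \ref{t:wide} holds for $\e=1/2$, and also $n(G)\le\frac12\prod_i\pi(G_i)$.
\end{proof}

\section{Comments}
\label{s:comments}

Several questions remain.

\begin{enumerate}
\item
Let $\beta^*$ be the limit superior of $\pi(G\bx H)/(\pi(G)\pi(H))$ as both orders tend to infinity.
Theorem \ref{t:lower} and (\ref{e:AHK}) give $1<\beta^*\le2$.
What is its value?
Is it less than $2$?
\item
Can the constant $K+1$ in Corollary \ref{c:upper} be replaced by $2$?
\item
Does the best constant for $k$ factors tend to $1$ as $k\to\infty$, uniformly in the factors?
By Theorem \ref{t:wide}, it is enough to consider products in which, for each fixed $t$, almost every factor has $\pi_t(G_i)$ close to $t\pi(G_i)$.
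\item
Our examples have pebbling number a very large constant times their order.
Does $\pi(G\bx H)\le(1+o(1))\pi(G)\pi(H)$ hold for large graphs with $\pi(G)=n(G)$ and $\pi(H)=n(H)$?
\item
The construction relies on many long parallel routes, and so is far from chordal.
Does Graham's inequality hold when both factors are chordal?
Powers of paths, whose $t$-fold pebbling numbers are known from \cite{AlcHur}, would be a natural first case.
\end{enumerate}

\end{document}
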